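# The fractional Yamabe problem in all orders: existence and infinite multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P$ be a self-adjoint classical pseudodifferential operator with principal symbol $|\xi|^{2\gamma}$ on a closed $n$-manifold, where $0<\gamma<n/2$. We prove that if $P$ satisfies the maximum principle, then $Pu=u^{(n+2\gamma)/(n-2\gamma)}$ has a positive solution. This proves the conjecture of Ndiaye, Sire and Sun, and solves the fractional Yamabe problem of González and Qing on general asymptotically hyperbolic manifolds. We also prove that a sign condition at a single point forces infinitely many solutions. This is new even for $-\Delta+h$.

## 1. Introduction

Throughout, $(M,g)$ is a smooth closed connected Riemannian manifold of dimension $n\ge2$, and
$$0<\gamma<\frac n2,\qquad r=\frac{n+2\gamma}{n-2\gamma}.$$

Let $(X^{n+1},g_+)$ be a smoothly conformally compact asymptotically hyperbolic (AH) manifold with conformal infinity $(M,[g])$. Near $M$ write $g_+=\rho^{-2}(d\rho^2+g+\rho g_1+\cdots)$, and let $H=-\frac1{2n}\operatorname{tr}_gg_1$ be the mean curvature. The scattering operator $S(s)$ defines the conformally covariant operators
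$$P_\gamma=2^{2\gamma}\frac{\Gamma(\gamma)}{\Gamma(-\gamma)}\,S\Big(\frac n2+\gamma\Big).$$
Away from the poles of this family, $P_\gamma$ is a real self-adjoint classical pseudodifferential operator with principal symbol $|\xi|_g^{2\gamma}$ [GZ, JS]. The fractional Yamabe problem asks for a conformal metric whose curvature $Q_\gamma=P_\gamma1$ is constant, that is, for a positive solution of $P_\gamma u=cu^r$.

### Previous results

* For $\gamma\in(0,1)$ the problem was posed by González and Qing [GQ]. The standing hypothesis is $\lambda_1(-\Delta_{g_+})>\frac{n^2}4-\gamma^2$. The case where $P_\gamma$ is not positive definite was settled in [GQ]. The positive case was solved under additional assumptions on the mean curvature, second fundamental form, Weyl tensor, dimension, or curvature decay of $g_+$ [GQ, GW, KMW, NSS].
* For Poincaré–Einstein manifolds, Mayer–Ndiaye [MaN] and Ndiaye–Sire–Sun [NSS] completed the range $\gamma\in(0,1)$. The paper [NSS] also treats $1<\gamma<2$ under hypotheses implying the strong maximum principle. It conjectures that the strong maximum principle suffices for every $\gamma\in(0,n/2)$.
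* For $\gamma>2$, existence was known for certain hyperbolic quotients [QR], and for integer-order GJMS operators with positive Yamabe constant and positive Green function [MV, MN].
* For coercive $-\Delta+h$ with smooth $h$, existence was proved by Bahri and Brezis [BB] for $n\le5$, and recently by Chen and Ma [CM] in all dimensions. The solution set is compact if $h<\frac{n-2}{4(n-1)}\mathrm{Scal}$ everywhere [D]. Above this threshold, infinitely many solutions had been constructed under symmetry assumptions, for example on round spheres [CWY, VW].

### New results

Call $P$ **admissible** if it is a real self-adjoint classical pseudodifferential operator of order $2\gamma$ with principal symbol $|\xi|_g^{2\gamma}$, and it satisfies the maximum principle:
$$u\in C^\infty(M),\quad Pu\ge0\quad\Longrightarrow\quad u\ge0.\tag{MP}$$
We assume neither conformal covariance nor positive definiteness.

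**Theorem A.** *If $P$ is admissible, then $Pu=u^r$ has a smooth positive solution.*

Section 3 attaches to $P$ continuous functions $e_j$ on $M$, one for each integer $1\le j\le n-2\gamma$. They are the coefficients in the energy expansion of a corrected bubble, and they depend only on the singularity of the Green function.

**Theorem B.** *Let $P$ be admissible. Suppose that some $e_j$ is not identically zero, and that the first such function is positive at some point. Then $Pu=u^r$ has infinitely many smooth positive solutions. They realize infinitely many values of $\int u^{r+1}$ and are not uniformly bounded.*

**Corollary 1.** *Let $(X,g_+)$ be any AH manifold as above.*

(a) *Let $\gamma\in(0,n/2)$. If $P_\gamma$ is defined and satisfies (MP), then $[g]$ contains a metric with $Q_\gamma\equiv1$.*

(b) *Let $\gamma\in(0,1)$ and $\lambda_1(-\Delta_{g_+})>\frac{n^2}4-\gamma^2$. If $\gamma=\frac12$, assume $H=0$, so that $S$ has no pole there. Then $[g]$ contains a metric of constant $Q_\gamma$.*

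(c) *In (b), suppose that $\gamma<\frac12$, that $P_\gamma$ is positive definite, and that $H>0$ at one point. Then the metrics in $[g]$ with $Q_\gamma\equiv1$ form an infinite, noncompact set.*

Part (a) proves the conjecture of [NSS], without the Einstein condition. Part (b) settles the problem of [GQ].

**Corollary 2.** *Let $n\ge4$ and $h\in C^\infty(M)$, with $-\Delta+h$ coercive. If $h>\frac{n-2}{4(n-1)}\mathrm{Scal}$ at one point, then $-\Delta u+hu=u^{\frac{n+2}{n-2}}$ has infinitely many positive solutions, and they are not uniformly bounded.*

Thus the compactness threshold in [D] is sharp on every manifold of dimension at least four: every smooth coercive potential that exceeds it somewhere has a noncompact solution set.

Our solutions need not be minimizers. We neither use nor prove a positive mass theorem.

### Method

Earlier proofs compute the first nonzero coefficient in the energy of a bubble and determine its sign. We show that every possible outcome produces a solution.

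* If the first nonzero coefficient is negative somewhere, minimization works.
* If all coefficients vanish, we use the barycenter argument of Bahri and Coron [BC].
* If the first nonzero coefficient is positive somewhere, we prove an improved local Hardy–Littlewood–Sobolev (HLS) inequality and use it as the barrier in a linking argument.

The topological scheme in the third case was used by Chen and Ma [CM] for $-\Delta+h$: they intersect measures carried by the fibers of a map to $\mathbb R^{n-1}$ with a compact family of equal-mass configurations. The new ingredients here are the alternative for arbitrary operators (Proposition 5), a barrier valid for nonlocal operators (Lemma 10), and the use of energy windows of shrinking length to obtain multiplicity.

## 2. The integral equation

Put
$$\lambda=n-2\gamma,\qquad q=\frac{2n}{n+2\gamma}=1+\frac1r,\qquad q'=r+1=\frac{2n}\lambda,\qquad \beta=\frac n{2\gamma}=\frac q{2-q}.$$
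We write $\|\cdot\|$ for the $L^q$ norm and $\langle x\rangle=(1+|x|^2)^{1/2}$. Kernels are identified with their integral operators. Dilations are normalized to preserve $\|\cdot\|$.

On $\mathbb R^n$ let $K_0(x,y)=c_*|x-y|^{-\lambda}$, with $c_*$ chosen so that the HLS inequality $\langle K_0f,f\rangle\le\|f\|^2$ is sharp. We use four known facts.

**(E1)** [Lb] The function $\Phi=c\langle x\rangle^{-n-2\gamma}$ with $\|\Phi\|=1$ is an extremal, and $U:=K_0\Phi=\Phi^{1/r}$.

**(E2)** [Ln, Lb] If $f_k\ge0$, $\|f_k\|=1$ and $\langle K_0f_k,f_k\rangle\to1$, then $f_k\to\Phi$ in $L^q$ after translations and dilations.

**(E3)** [CLO, Li] Every nonzero nonnegative $L^q$ solution of $f=(K_0f)^r$ equals $\Phi$ up to translation and dilation.

**(E4)** Under stereographic projection, $d\nu=\Phi^qdx$ is the round probability measure, and $T\psi=U^{-1}K_0(\Phi\psi)$ is a Riesz potential on $S^n$. It is compact on $L^\infty$. By the Funk–Hecke formula it acts on the spherical harmonics $\mathcal H_k$ by eigenvalues $1=\theta_0>\theta_1=1/r>\theta_2>\cdots>0$.

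### The kernel

By (MP), $P$ is invertible and $P^{-1}$ has a nonnegative kernel. Let $K$ be the positive multiple of $P^{-1}$ whose leading singularity is $c_*d(x,y)^{-\lambda}$. Then $0\le K\le Cd^{-\lambda}$, and $K\ge cd^{-\lambda}$ near the diagonal.

Let $\vartheta_a$ be the volume density in normal coordinates at $a$. We transfer functions to these coordinates by the $L^q$ isometry $f\mapsto\vartheta_a^{1/q}f\circ\exp_a$. The kernel becomes
$$K^{(a)}(x,y)=\vartheta_a(x)^{1/q'}K(\exp_ax,\exp_ay)\,\vartheta_a(y)^{1/q'}.$$
Uniformly in $a$, for small $x$ and $y$,
$$K^{(a)}(x,y)=\sum_{0\le j<\lambda}K_j(x,y)+\ell(a)\log\frac1{|x-y|}+O\Big(\frac{(|x|+|y|)^\lambda}{|x-y|^\lambda}\Big).\tag{2.1}$$
Here $\ell$ is smooth, and vanishes unless $\lambda\in\mathbb N$. Each $K_j$ is homogeneous of degree $j-\lambda$ in $(x,y)$ and satisfies $|K_j|\le C(|x|+|y|)^j|x-y|^{-\lambda}$. It depends continuously on $a$ in the norm given by the best such $C$.

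To see this, recall that the kernel of a classical operator of order $-2\gamma$ has the form
$$\sum_{j<\lambda}k_j(x,x-y)+\ell(x)\log\frac1{|x-y|}+O(1),$$
with $k_j(x,z)$ smooth for $z\ne0$ and homogeneous of degree $j-\lambda$ in $z$ [T, Ch. 7]. Taylor expansion in the first variable gives (2.1).

### Functionals

Let $\mathcal C=\{f\in L^q(M):f\ge0,\ f\ne0\}$. A **solution** means an $f\in\mathcal C$ with $f=(Kf)^r$.

**Lemma 1.** *If $f$ is a solution, then $u=Kf$ is smooth and positive. Hence a fixed multiple of $u$ solves $Pu=u^r$.*

*Proof.* Write $u=K(Wu)+K(u^r1_{u\le L})$, where $W=u^{r-1}1_{u>L}$. The last term is bounded, and $\|W\|_\beta\to0$ as $L\to\infty$. Given $s\in[q',\infty)$, the HLS inequality shows that $K(W\,\cdot)$ is a contraction on both $L^{q'}$ and $L^s$ for large $L$. So $u\in L^s$ for all finite $s$, and $u$ is continuous.

If $u(x)=0$, then $f$ vanishes near $x$, and so does $u$. Thus $u>0$ by connectedness. Smoothness follows by bootstrapping in Hölder spaces. ∎

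For $f\in\mathcal C$ we have $\langle Kf,f\rangle>0$. Put $w=Kf/f^{1/r}$ on $\{f>0\}$, and let $\bar w=\langle Kf,f\rangle/\|f\|^q$ be its mean with respect to the probability measure $\mu_f=f^qdv_g/\|f\|^q$. Define
$$\begin{aligned}
\mathcal I(f)&=(\beta+1)\|f\|^q-\beta\langle Kf,f\rangle=\|f\|^q\big(1+\beta(1-\bar w)\big),\\
\mathcal J(f)&=\big(\|f\|^2/\langle Kf,f\rangle\big)^\beta=\|f\|^q\,\bar w^{-\beta},\\
\mathcal E(f)&=\int_{f>0}(f/Kf)^\beta=\int_{f>0}f^qw^{-\beta}.
\end{aligned}$$
Convexity of $w^{-\beta}$ gives
$$\mathcal I\le\mathcal J\le\mathcal E.$$
The functional $\mathcal J$ is invariant under multiplication by positive constants, and $\inf\mathcal J>0$.

### Quantization

Call a sequence $f_k\ge0$ an *approximate solution* if it is bounded in $L^q$ and $\|f_k-(Kf_k)^r\|\to0$. The following is an integral version of Struwe's compactness theorem.

**Lemma 2.** *Along a subsequence, an approximate solution satisfies*
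$$f_k^qdv_g\rightharpoonup f^qdv_g+\sum_{i=1}^m\delta_{a_i}.$$
*Here $f$ is a solution or zero, $m\ge0$, and the points $a_i$ need not be distinct.*

*Proof.* We pass to subsequences freely.

*Step 1: removing the weak limit.* This step applies both on $M$ and, with $K_0$, on $\mathbb R^n$. Let $f_k\rightharpoonup f$. Since $K:L^q\to L^1_{\rm loc}$ is compact, $Kf_k\to Kf$ almost everywhere. Hence $f_k\to f=(Kf)^r$ almost everywhere.

Put $h_k=(f_k-f)_+$. Dominated convergence gives $f_k=f+h_k+o(1)$ in $L^q$. Both $h_k$ and $Kh_k$ tend to zero almost everywhere. The Brezis–Lieb argument gives
$$f_k^q-f^q-h_k^q\to0\ \text{ in }L^1,\qquad (Kf+Kh_k)^r-(Kf)^r-(Kh_k)^r\to0\ \text{ in }L^q.$$
So $h_k$ is again an approximate solution.

*Step 2: on $\mathbb R^n$, $\lim\|f_k\|^q$ is an integer.* Let $N(f)=\sup_B|B|^{-1/q'}\int_Bf$, the supremum being over balls, and let $\mathcal M$ be the maximal operator. Splitting the integral at radius $R$, as in Hedberg's argument, gives
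$$K_0f\le C\big(R^{2\gamma}\mathcal Mf+R^{-\lambda/2}N(f)\big).$$
Optimizing in $R$ yields $(K_0f)^{q'}\le CN(f)^{q'-q}(\mathcal Mf)^q$.

If $\lim\|f_k\|>0$, it follows that $N(f_k)\ge c$. After translations and dilations the weak limit is then nonzero. By (E3) and Step 1, removing it lowers $\lim\|f_k\|^q$ by exactly one. Iterate.

*Step 3: on $M$.* By Step 1 we may assume $\|f_k\|_1\to0$. Let $f_k^qdv_g\rightharpoonup\mu$. For continuous $\chi\ge0$ and every $\eta>0$, the kernel of $[K,\chi]$ is bounded by $\eta d^{-\lambda}+C_\eta$. Thus $[K,\chi]f_k\to0$ in $L^{q'}$.

Since also $(Kf_k)^{q'}dv_g\rightharpoonup\mu$, the HLS inequality gives $\|\chi\|_{L^{q'}(\mu)}\le C\|\chi\|_{L^q(\mu)}$. Every Borel set therefore has measure zero or at least $c$. So $\mu$ consists of finitely many atoms.

Let $a$ be an atom, and let $\chi$ be a cutoff equal to one near $a$ and zero near the other atoms. Put $h_k=f_k1_{B(a,\delta_k)}$, where $\delta_k\to0$ slowly. Then $h_k=\chi f_k+o(1)=\chi^rf_k+o(1)$, so $h_k$ is an approximate solution.

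In normal coordinates it is also an approximate solution for $K_0$. Indeed, $K^{(a)}/K_0$ is close to one on a small fixed ball. Outside that ball, both potentials tend to zero in $L^{q'}$, because $\|h_k\|_1\to0$. Step 2 shows that $\mu(\{a\})$ is an integer. ∎

### A descending flow

Define
$$V(f)=(Kf/\bar w)_+^r-f,\qquad \omega(f)=\|V(f)\|/\|f\|.$$
The field $V$ is $C^1$ and homogeneous of degree one on $\{\langle Kf,f\rangle>0\}\subset L^q$. Its derivative is bounded on each sublevel $\{\mathcal J\le L\}$. Its flow $\varphi_t$ preserves $\mathcal C$, by variation of constants.

With $\tilde f=f+V(f)$, Hölder's inequality gives, on $\{\mathcal J\le L\}$,
$$\frac d{dt}\log\mathcal J=-\frac{2\beta}{\|f\|^q}\int(\tilde f^{\,q-1}-f^{q-1})(\tilde f-f)\le-c_L\,\omega^2.\tag{2.2}$$
The quantities $\|f\|$ and $\|V(f)\|$ have bounded logarithmic derivatives along the flow. So the flow exists for all $t\ge0$, and
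$$\omega(\varphi_tf)\le e^{C_L|t-s|}\,\omega(\varphi_sf).\tag{2.3}$$

Call $c$ a *PS level* if $\mathcal J(f_k)\to c$ and $\omega(f_k)\to0$ for some $f_k\in\mathcal C$. If $[c,c']$ contains no PS level, then by (2.2) the flow carries $\{\mathcal J\le c'\}$ into $\{\mathcal J<c\}$ in a fixed finite time. In particular, $\inf\mathcal J$ is a PS level.

Scaling such a sequence so that $\bar w=1$ makes it an approximate solution with $\|f_k\|^q=\mathcal J(f_k)$. By Lemma 2,
$$\text{every PS level equals }\|f\|^q+m,\ \text{ with $f$ a solution or zero and }m\in\mathbb N_0.\tag{2.4}$$
Consequently, if there is no solution, then all PS levels are integers and $\mathcal J\ge1$ on $\mathcal C$.

## 3. One bubble

Since $q<2$, the functional $\mathcal I$ is not $C^2$. We obtain a second-order lower bound by duality, following an idea of Carlen [C].

**Lemma 3.** *There is $c_0=c_0(n,\gamma)\in(0,\frac12)$ with the following property. Suppose that $b\ge0$ and $b+v\ge0$ on $\mathbb R^n$, that $\|b-\Phi\|+\|v\|$ is sufficiently small, and that $\int vU\zeta\,dx=0$ for all $\zeta\in\mathcal H_0\oplus\mathcal H_1$. Then*
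$$D(b,v):=\frac1q\int\big[(b+v)^q-b^q-qb^{q-1}v\big]\ \ge\ \frac12\langle K_0v,v\rangle+c_0\|v\|^2.$$

*Proof.* Put $u=b^{1/r}$. For $\phi\in L^{q'}$, Young's inequality gives
$$\begin{aligned}D(b,v)&\ge\int v\phi-\frac1{q'}\int\big[|u+\phi|^{q'}-u^{q'}-q'u^r\phi\big]\\&=\int v\phi-\frac r2\int U^{r-1}\phi^2+o(1)\|\phi\|_{q'}^2\end{aligned}$$
as $\|b-\Phi\|+\|\phi\|_{q'}\to0$. The expansion is valid because $q'>2$.

By (E4) and orthogonality, $r\int U^{r-1}(K_0v)^2\le\theta\langle K_0v,v\rangle$, where $\theta=r\theta_2<1$. The choice $\phi=K_0v$ therefore gives
$$D\ge(1-\theta/2)\langle K_0v,v\rangle-o(\|v\|^2).$$
The choice $\phi=r^{-1}\|v\|^{2-q}|v|^{q-2}v$, together with Hölder's inequality, gives $D\ge(\frac1{2r}-o(1))\|v\|^2$. Add these two bounds with weights $\frac1{2-\theta}$ and $\frac{1-\theta}{2-\theta}$. ∎

### Corrected bubbles

Let $\mathcal X_s$ be the space of functions on $\mathbb R^n$ with $\sup\langle x\rangle^{-s}|\psi|<\infty$. For $0\le s<n$ we have $\mathcal X_s\subset L^1(\nu)$ and
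$$T:\mathcal X_s\to\mathcal X_{(s-\gamma)_+}.\tag{3.1}$$
Indeed, the elementary estimate for the Riesz potential of $\langle y\rangle^{s-n-2\gamma}$ gives $T\langle\cdot\rangle^s\le C\langle x\rangle^{(s-2\gamma)_+}$, with an extra logarithm if $s=2\gamma$. It follows that $T_i\psi:=U^{-1}K_i(\Phi\psi)$ maps $\mathcal X_s$ to $\mathcal X_{s+i}$ whenever $s+i<n$.

The operator $1-rT$ is invertible on the functions in $\mathcal X_s$ that are $\nu$-orthogonal to $\mathcal H_1$. For $s=0$ this follows from (E4) and the Fredholm alternative. In general, (3.1) shows that $T^N\mathcal X_s\subset\mathcal X_0$ for some $N$. The inverse is then $\sum_{i<N}(rT)^i+(1-rT)^{-1}(rT)^N$.

We seek
$$\Psi=1+\sum_{1\le j<\lambda}\varepsilon^j\psi_j,\qquad \zeta=\sum_{1\le j<\lambda}\varepsilon^j\zeta_j,$$
with $\psi_j\in\mathcal X_j$, $\psi_j\perp\mathcal H_1$ and $\zeta_j\in\mathcal H_1$, such that
$$\Psi^{1/r}-\sum_{0\le i<\lambda}\varepsilon^iT_i\Psi=\zeta\tag{3.2}$$
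holds as an identity of power series in $\varepsilon$ at all orders below $\lambda$.

At order $j$ the equation reads $(\frac1r-T)\psi_j=h_j+\zeta_j$, where $h_j\in\mathcal X_j$ is determined by the previous terms. Since $j<\lambda<n$, it has a unique solution $(\psi_j,\zeta_j)$. The solution depends continuously on $a$ and is equivariant under changes of orthonormal frame.

Fix a small $\delta_0>0$ and put $\mathbb B_\varepsilon=\{|x|<\delta_0/\varepsilon\}$. We choose $\delta_0$ so that, for $\varepsilon\le\delta_0$, the rescaled kernel $K^\varepsilon(x,y)=\varepsilon^\lambda K^{(a)}(\varepsilon x,\varepsilon y)$ and the function $\Psi$ satisfy
$$|K^\varepsilon-K_0|\le c_0K_0,\qquad|\Psi-1|\le\tfrac12\qquad\text{on }\mathbb B_\varepsilon.\tag{3.3}$$
Let $R_{a,\varepsilon}:L^q(B(a,\delta_0))\to L^q(\mathbb B_\varepsilon)$ be the isometry given by transfer to normal coordinates followed by dilation. Define $b_{a,\varepsilon}\in\mathcal C$, supported in $B(a,\delta_0)$, by
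$$R_{a,\varepsilon}b_{a,\varepsilon}=b:=\Phi\Psi1_{\mathbb B_\varepsilon}.$$
The map $(a,\varepsilon)\mapsto b_{a,\varepsilon}$ is continuous into $L^q$, and $\|b_{a,\varepsilon}\|_1\le C\varepsilon^{\lambda/2}$. Moreover $b\to\Phi$ in $L^q$ as $\varepsilon\to0$. All estimates below are uniform in $a$, and $|\zeta|$ denotes the $L^2(\nu)$ norm.

**Lemma 4.** *There are continuous functions $e_j$ on $M$, with $e_\lambda=0$ if $\lambda\notin\mathbb N$, such that both $\mathcal I(b_{a,\varepsilon})$ and $\mathcal J(b_{a,\varepsilon})$ equal*
$$1+\sum_{1\le j<\lambda}e_j(a)\varepsilon^j+e_\lambda(a)\,\varepsilon^\lambda\log\frac1\varepsilon+O(\varepsilon^\lambda).\tag{3.4}$$
*Moreover,*
$$\|b^{1/r}-K^\varepsilon b-U\zeta\|_{L^{q'}(\mathbb B_\varepsilon)}\le C\varepsilon^{\lambda/2},\tag{3.5}$$
$$\mathcal E(b_{a,\varepsilon})\le\mathcal I(b_{a,\varepsilon})+C(|\zeta|^2+\varepsilon^\lambda).\tag{3.6}$$

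*Proof.* Let $m_0=\int\Phi$. We claim that on $\mathbb B_\varepsilon$
$$b^{1/r}-K^\varepsilon b=U\zeta-m_0\ell(a)\,\varepsilon^\lambda\log\frac1{\varepsilon\langle x\rangle}+O(\varepsilon^\lambda).\tag{3.7}$$
Put $t=\varepsilon(\langle x\rangle+\langle y\rangle)$ and $\psi_0=1$. Then $\varepsilon^{i+j}K_i(x,y)\psi_j(y)=O(t^{i+j}|x-y|^{-\lambda})$. Apart from the logarithm, the integral $K^\varepsilon b$ differs from its formal counterpart in (3.2) by three kinds of terms:

* those with $i+j\ge\lambda$ and $y\in\mathbb B_\varepsilon$, where $t\le4\delta_0$;
* those with $i+j<\lambda$ and $y\notin\mathbb B_\varepsilon$, where $t\ge\delta_0$;
* the remainder in (2.1).

Each is $O(t^\lambda|x-y|^{-\lambda})$. By (3.1), its integral against $\Phi(y)$ is $O(\varepsilon^\lambda\langle x\rangle^\lambda U)=O(\varepsilon^\lambda)$. The Taylor remainder of $U\Psi^{1/r}$ obeys the same bound. For the logarithmic term, use
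$$\int\Big|\log\frac{|x-y|}{\langle x\rangle}\Big|\Phi(y)\,dy\le C,\qquad\int b=m_0+O(\varepsilon^{\min(1,\gamma)}).$$
This proves (3.7). Since $|\mathbb B_\varepsilon|^{1/q'}=C\varepsilon^{-\lambda/2}$, it also gives (3.5).

By construction $\int_{\mathbb R^n}\Psi\zeta\,d\nu=0$, and the part of this integral outside $\mathbb B_\varepsilon$ is $O(\varepsilon^n)$. Integrating (3.7) against $b$ therefore gives
$$\|b\|^q-\langle K^\varepsilon b,b\rangle=-m_0^2\ell(a)\,\varepsilon^\lambda\log\tfrac1\varepsilon+O(\varepsilon^\lambda).$$
Since $\langle x\rangle^\lambda\in L^1(\nu)$, Taylor expansion of $\Psi^q$ gives
$$\|b\|^q=1+\sum_{1\le j<\lambda}e_j(a)\varepsilon^j+O(\varepsilon^\lambda),$$
which defines $e_j$ for $j<\lambda$. These two formulas prove (3.4), with $e_\lambda=-\beta m_0^2\ell$.

Finally, (3.3) gives $c\le w\le C$ on $\mathbb B_\varepsilon$, and (3.7) gives $|w-1|\le C\big(|\zeta|+(\varepsilon\langle x\rangle)^{\lambda/2}\big)$. Thus
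$$\mathcal E-\mathcal I=\int b^q\big(w^{-\beta}-1+\beta(w-1)\big)\le C\int b^q(w-1)^2\le C(|\zeta|^2+\varepsilon^\lambda).\qquad∎$$

For later use, suppose that $j<\lambda$ and $K_1=\dots=K_{j-1}=0$ at $a$. Then $e_j=q\int\psi_j\,d\nu$. Integrating the equation for $\psi_j$ gives
$$e_j(a)=-\beta\langle K_j\Phi,\Phi\rangle.\tag{3.8}$$

Put $E(\varepsilon)=\sup_a\mathcal E(b_{a,\varepsilon})$. Lemma 4 shows that $E(\varepsilon)\to1$, and that
$$E(\varepsilon)\le1+C\varepsilon\log(1/\varepsilon)\qquad\text{if }\lambda\ge1.\tag{3.9}$$

**Proposition 5.**

(i) *If all $e_j$ vanish identically and $\mathcal J\ge1$ on $\mathcal C$, then $E(\varepsilon)\le1+C\varepsilon^\lambda$.*

(ii) *Under the hypothesis of Theorem B, there is a nonempty open set $O\subset M$ with the following property. For every $a_0\in O$ and $\Lambda>0$ there is $\delta>0$ such that*
$$\langle Kf,f\rangle+\Lambda\|f\|_1^2\le\|f\|^2\quad\text{for all $f\ge0$ supported in }B(a_0,\delta).\tag{3.10}$$

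*Proof.* (i) Consider $b_s=b(1-s\zeta)$, regarded as a function on $M$. The function $s\mapsto\mathcal J(b_s)$ has second derivative $O(|\zeta|^2)$ on $[0,1]$. Its derivative at zero is
$$-2\beta\,\bar w^{-\beta}\int b\zeta\,\big(b^{1/r}-\bar w^{-1}K^\varepsilon b\big).$$
The proof of Lemma 4 gives $\bar w=1+O(\varepsilon^{\lambda/2})$. Hence (3.4) and (3.5) yield
$$1\le\mathcal J(b_s)\le1+C\varepsilon^\lambda-cs|\zeta|^2+Cs|\zeta|\varepsilon^{\lambda/2}+Cs^2|\zeta|^2.$$
A small fixed $s>0$ gives $|\zeta|^2\le C\varepsilon^\lambda$. Now apply (3.6).

(ii) Choose an open set $O$ on which the first nonzero $e_j$ has a positive lower bound. For $a\in O$ and small $\varepsilon$,
$$\mathcal I(b_{a,\varepsilon})\ge1+c\,\varepsilon^\lambda\log(1/\varepsilon).$$
Suppose that (3.10) fails for functions $f_k$ supported in $B(a_0,1/k)$, with $\|f_k\|=1$. Then $\|f_k\|_1\to0$, and $K^{(a_0)}/K_0\to1$ on the supports. So $\langle Kf_k,f_k\rangle\to1$. Fix a smooth orthonormal frame near $a_0$. By (E2) there are $a_k\to a_0$ and $\varepsilon_k\to0$ with $R_{a_k,\varepsilon_k}f_k\to\Phi$.

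We adjust the parameters to obtain orthogonality. For $(\alpha,y,s)$ near $(1,0,1)$, set $a=\exp_{a_k}(\varepsilon_ky)$, $\varepsilon=s\varepsilon_k$, and
$$v=R_{a,\varepsilon}(\alpha f_k-b_{a,\varepsilon}).$$
The transition maps between the rescaled charts converge in $C^1_{\rm loc}$ to $x\mapsto y+sx$. So $v\to\alpha s^{n/q}\Phi(y+s\,\cdot)-\Phi$ in $L^q$, uniformly in the parameters.

The parameter derivatives of this limit at $(1,0,1)$ form a basis of $\Phi\cdot(\mathcal H_0\oplus\mathcal H_1)$. Its $n+2$ pairings with $U\cdot(\mathcal H_0\oplus\mathcal H_1)$ therefore have a nondegenerate zero there. By Brouwer degree, we can choose $(\alpha,y,s)\to(1,0,1)$ so that $v$ is orthogonal to $U\cdot(\mathcal H_0\oplus\mathcal H_1)$. Then $\|v\|\to0$.

Lemma 3, (3.3) and (3.5) now give
$$\begin{aligned}\mathcal J(f_k)\ge\mathcal I(\alpha f_k)&=\mathcal I(b_{a,\varepsilon})+2\beta\Big[\int(b^{1/r}-K^\varepsilon b)v+D(b,v)-\tfrac12\langle K^\varepsilon v,v\rangle\Big]\\&\ge1+c\,\varepsilon^\lambda\log(1/\varepsilon)-C\varepsilon^{\lambda/2}\|v\|+c\|v\|^2.\end{aligned}$$
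Thus, for large $k$,
$$1-\langle Kf_k,f_k\rangle\ge c'\big(\varepsilon^\lambda\log(1/\varepsilon)+\|v\|^2\big).$$
On the other hand,
$$\alpha\|f_k\|_1\le C\varepsilon^{\lambda/2}+|B(a_0,1/k)|^{1/q'}\|v\|.$$
So $\|f_k\|_1^2=o\big(1-\langle Kf_k,f_k\rangle\big)$, a contradiction. ∎

## 4. Sums of bubbles

Let $\mathcal P$ be the compact space of probability measures on $M$, with the Wasserstein distance $W_1$. We use the following subspaces:

* $\mathcal B_p$, the measures supported on at most $p$ points, with $\mathcal B_0=\emptyset$;
* $\Omega_p=\mathcal B_p\setminus\mathcal B_{p-1}$, a manifold of dimension $(n+1)p-1$;
* $S_p=\{\frac1p\sum_{i=1}^p\delta_{a_i}\}$, the $p$-th symmetric product of $M$.

These spaces can be triangulated. Realize $M$ as a polyhedron in Euclidean space. Moments of degree at most $2p$ then embed $\mathcal B_p$, $\mathcal B_{p-1}$ and $S_p$ as compact semialgebraic sets. In particular, $S_p$ is an absolute neighborhood retract. Fix a retraction $\mathsf s_p$ of a neighborhood of $S_p$ in $\mathcal P$ onto $S_p$.

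Define the continuous map
$$F_\varepsilon:\mathcal B_p\to\mathcal C,\qquad F_\varepsilon\Big(\sum t_i\delta_{a_i}\Big)=\sum t_ib_{a_i,\varepsilon}.$$
Set $\varepsilon_{ij}=\big(\varepsilon/(\varepsilon+d(a_i,a_j))\big)^\lambda$ if $d(a_i,a_j)\le\delta_0/2$, and $\varepsilon_{ij}=0$ otherwise.

The next lemma adapts a convexity inequality of [BC]. In the integral formulation it has no error terms.

**Lemma 6.** *There is $c_1>0$ such that for all small $\varepsilon$, all $p$, and all $\sigma=\sum t_i\delta_{a_i}\in\Omega_p$,*
$$\mathcal J(F_\varepsilon\sigma)\le pE(\varepsilon)-c_1\min\Big(1,\sum_{i\ne j}\varepsilon_{ij}\Big).$$

*Proof.* Write $b_i=b_{a_i,\varepsilon}$, $f=F_\varepsilon\sigma$ and $\tau_i=t_iKb_i/Kf$, with the convention $0/0=0$. Where $Kf>0$ we have $\sum\tau_i=1$ and $f/Kf=\sum\tau_i\,b_i/Kb_i$. By convexity,
$$\mathcal J(f)\le\mathcal E(f)\le\sum_i\mathcal E(b_i)-\sum_i\int(1-\tau_i)(b_i/Kb_i)^\beta.$$
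On $B(a_i,\varepsilon)$ we have
$$(b_i/Kb_i)^\beta\ge c\varepsilon^{-n},\qquad Kb_i\le C\varepsilon^{-\lambda/2},\qquad Kb_j\ge c\varepsilon^{-\lambda/2}\varepsilon_{ij}.$$
So the subtracted sum is at least $c\sum_i\min\big(1,\sum_{j\ne i}\frac{t_j}{t_i}\varepsilon_{ij}\big)$. Conclude using $\frac{t_j}{t_i}+\frac{t_i}{t_j}\ge2$. ∎

**Lemma 7.** *Fix $p$. Suppose that $\varepsilon_k\to0$, that $\sigma_k\in\mathcal B_p$, and that $f_k=F_{\varepsilon_k}\sigma_k$ satisfies $\mathcal J(f_k)\ge p$. Then $\sigma_k\in\Omega_p$ for large $k$, all weights tend to $1/p$, and*
$$\mathcal J(f_k)\to p,\qquad\omega(f_k)\to0,\qquad W_1(\mu_{f_k},\sigma_k)\to0.$$

*Proof.* By Lemma 6 there are exactly $p$ atoms, and $d(a_i,a_j)/\varepsilon_k\to\infty$. So the $b_i$ have disjoint supports, up to errors that tend to zero in $L^q$. Also $\|Kb_i-b_i^{1/r}\|_{q'}\to0$, by (3.5) and the bound $Kb_i\le C\varepsilon_k^{\lambda/2}$ outside $B(a_i,\delta_0)$. Therefore
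$$\mathcal J(f_k)=\frac{(\sum t_i^q)^{2\beta/q}}{(\sum t_i^2)^\beta}+o(1).$$
The fraction is at most $p$, with equality only for equal weights. So $t_i\to1/p$, and $pf_k=\sum b_i+o(1)$ is an approximate solution. All the assertions follow. ∎

## 5. The case of vanishing coefficients

**Proposition 8.** *If all $e_j$ vanish identically, there is a solution.*

This is the argument of [BC], which we give in full. Homology has $\mathbb Z_2$ coefficients.

*Proof.* Suppose there is no solution. Put $A_p=\{f\in\mathcal C:\mathcal J(f)<p+1\}$. Then $A_0=\emptyset$, and Proposition 5(i) gives $E(\varepsilon)\le1+C\varepsilon^\lambda$.

Cover $M$ by $N_0$ sets of diameter at most $\delta_0/2$. Any $p$ points then satisfy $\sum_{i\neq j}\varepsilon_{ij}\ge c(p^2/N_0-p)\varepsilon^\lambda$. By Lemma 6 there is $p_*$ such that, for all small $\varepsilon$, the map $F=F_\varepsilon$ satisfies
$$F(\mathcal B_p)\subset A_p\quad(p\le p_*),\qquad F(\mathcal B_{p_*})\subset A_{p_*-1}.$$

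Since $\mathcal B_{p-1}$ has codimension at least two in $\mathcal B_p$, the sum of the top simplices defines a fundamental class $[\mathcal B_p]$. Consider the statement
$$F_*[\mathcal B_p]=0\quad\text{in }H_*(A_p,A_{p-1}).\tag{$*_p$}$$
It holds for $p=p_*$. We show, for small $\varepsilon$, that $(*_p)$ implies $(*_{p-1})$ when $2\le p\le p_*$, and that $(*_1)$ is false.

*Localization.* Let $N(\eta)=\{|\mathcal J-p|<\eta,\ \omega<\eta\}$. By Lemma 2 we can fix $\eta<1$ so that $\mathsf s(f)=\mathsf s_p(\mu_f)$ is defined on $N=N(\eta)$.

If $\eta'$ is small enough, (2.2) and (2.3) give two properties:

* $\varphi_t$ maps $\{\mathcal J<p+\eta'\}$ into $A_{p-1}\cup N$ for all $t\ge1$;
* $\varphi_t$ maps $A_{p-1}\cup N(\eta')$ into $A_{p-1}\cup N$ for all $t\ge0$.

For the first, note that a trajectory still at level $\ge p$ at time $t\geq 1$ has $\omega(\varphi_tf)^2\le C\int_{t-1}^t\omega^2\le C\eta'$. The second follows from the first and from (2.3) on $[0,1]$. Also, there is no PS level in $(p,p+1)$, so every compact subset of $A_p$ flows into $\{\mathcal J<p+\eta'\}$ in finite time.

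By Lemma 7, $F(\mathcal B_p)\subset A_{p-1}\cup N(\eta')$ for small $\varepsilon$. Applying the flow to a bounding chain, we see that $(*_p)$ implies
$$F_*[\mathcal B_p]=0\quad\text{in }H_*(A_{p-1}\cup N,A_{p-1})\cong H_*(N,N\cap A_{p-1}).$$

Let $L=\{\sigma:\mathcal J(F\sigma)\ge p\}$, a compact subset of $\Omega_p$. Let $\mathsf e:\Omega_p\to S_p$ replace all weights by $1/p$. By Lemma 7, for small $\varepsilon$ the set $L$ has an open neighborhood $W\subset\Omega_p$ such that $F(W)\subset N$ and $\mathsf s\circ F$ is homotopic to $\mathsf e$ on $W$. The homotopy applies $\mathsf s_p$ to the segment from $\mu_{F\sigma}$ to $\mathsf e(\sigma)$. By excision, $F_*$ kills the fundamental class $[W]_L\in H_*(W,W\setminus L)$.

*Cap product.* Fix $a_0\in M$. Let $\Omega'\subset\Omega_p$ be the closed submanifold, of codimension $n$, of measures with an atom at $a_0$.

There is a class $o\in H^n(S_p)$ such that $\mathsf e^*o$ is Poincaré dual to $\Omega'$. To construct it, collapse the complement of a disc around $a_0$, and pull back the generator under the induced map $S_p\to SP^\infty S^n=K(\mathbb Z,n)$. This class lifts to $H^n(S_p,SP^p(M\setminus\{a_0\}))$. It restricts to the generator on each slice in which one point moves in the disc and the others stay outside. So its pullback is the Thom class of $\Omega'$.

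Naturality of the cap product gives
$$F_*(\mathsf e^*o\frown[W]_L)=\mathsf s^*o\frown F_*[W]_L=0.$$
Thus the fundamental class of $\Omega'$ in $H_*(\mathcal B_p,\mathcal B_p\setminus L)$ maps to zero in $H_*(A_p,A_{p-1})$.

For $p=1$, this says that a point is zero in $H_0(A_1,\emptyset)$, which is false.

For $p\ge2$, map the cone over $\mathcal B_{p-1}$ into $\mathcal B_p$ by $(\sigma,t)\mapsto(1-t)\sigma+t\delta_{a_0}$. The preimage of $\Omega_p$ is mapped homeomorphically onto $\Omega'$. Hence the relative fundamental class of the cone maps to the class of $\Omega'$, and so to zero in $H_*(A_p,A_{p-1})$. Taking its boundary gives $F_*[\mathcal B_{p-1}]=0$ in $H_*(A_{p-1})$. This implies $(*_{p-1})$ and completes the contradiction. ∎

## 6. The case of a positive coefficient

Assume the hypothesis of Theorem B, so that $\lambda\ge1$. Let $O$ be as in Proposition 5(ii). In this section we do not assume that solutions are absent.

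### Two intersecting submanifolds

The family $Z$ below is the binary-tree family familiar from Gromov's waist theorem [G]; compare also [CM].

**Lemma 9.** *There is a constant $C_1$ such that, for each large $p=2^k$, there are a compact submanifold $Z\subset\Omega_p$ and a properly embedded submanifold $Y\subset\Omega_p$, both without boundary, with the following properties.*

1. *The measures in $Z$ have equal weights and are supported in a coordinate ball inside $O$.*
2. *Membership in $Y$ depends only on the support. Every $\sigma\in Y$ has at least $p$ ordered pairs of distinct atoms at distance at most $C_1/p$.*
3. *$Y$ and $Z$ have complementary dimensions and meet transversally in an odd number of points.*

*Proof.* Let $\mathrm{Conf}_p$ be the manifold of $p$-element subsets of $M$. Let $\xi$ be the vector bundle over it whose fiber at $A$ consists of the functions $A\to\mathbb R^{n-1}$ modulo constants. Its rank is $(n-1)(p-1)$.

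Identify a coordinate ball in $O$ with the unit ball of $\mathbb R^n$. Index $p$ points by the words $w\in\{\pm1\}^k$, and write
$$x_w=\bar x+\sum_{j=1}^k10^{-j}\,w_j\,v_{w_1\dots w_{j-1}}.$$
There is one vector $v_u\in\mathbb R^n$ for each of the $p-1$ words $u$ of length less than $k$. The map $(\bar x,(v_u))\mapsto(x_w)$ is a linear isomorphism, namely the Haar expansion.

Let $\tilde Z=\{\bar x=0,\ |v_u|=1\text{ for all }u\}$. On $\tilde Z$, two points whose words first differ at place $j$ are at distance between $\frac{16}910^{-j}$ and $\frac{20}910^{-j}$. So the points are distinct, and their distances determine the binary tree. Two elements of $\tilde Z$ therefore give the same set exactly when they differ by an automorphism of the tree. This group has order $2^{p-1}$ and acts freely. The quotient $Z_0\subset\mathrm{Conf}_p$ is a closed manifold of dimension $(n-1)(p-1)$.

The coordinate projection $\mathbb R^n\to\mathbb R^{n-1}$ defines a section of $\xi|_{Z_0}$. On $\tilde Z$ it vanishes exactly when every $v_u$ is $\pm(0,\dots,0,1)$. These $2^{p-1}$ zeros are nondegenerate and form one orbit. Hence $\xi|_{Z_0}$ has odd Euler number.

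Next take a smooth triangulation of $M$. Map its vertices to points in general position in $\mathbb R^{n-1}$, and extend affinely to $\pi:M\to\mathbb R^{n-1}$. A fiber of $\pi$ meets each $n$-simplex in at most a segment. So for large $p$, each fiber is covered by $p/2$ open balls of diameter at most $C_1/p$. By compactness there is $\eta_p>0$ such that the same holds for every set $A$ with $\operatorname{diam}\pi(A)<\eta_p$. If such a set has $p$ points, it contains at least $p$ ordered pairs at distance at most $C_1/p$.

The map $\pi$ defines a continuous section of $\xi$. Approximate it uniformly by a smooth section that is transverse to zero both on $\mathrm{Conf}_p$ and on $Z_0$, and whose zeros satisfy $\operatorname{diam}\pi(A)<\eta_p$. Its zero set $Y_0$ meets $Z_0$ transversally in an odd number of points.

Let $Y$ consist of all measures whose support belongs to $Y_0$. Let $Z$ consist of the equal-weight measures whose support belongs to $Z_0$. ∎

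### The barrier

Fix $p$. In this subsection, balls and averages refer to the chosen coordinates.

Let $d_0$ be the least distance between two atoms of a measure in $Z$. Let $\Lambda_0$ bound $K$ on pairs of points at distance at least $d_0/2$. By Proposition 5(ii) and compactness, we can choose $\delta<d_0/10$ so that (3.10) holds with $\Lambda=p(\Lambda_0+2)$ on every ball of radius $2\delta$ centered at an atom of a measure in $Z$.

For small $\eta>0$, let $\mathcal N=\{\mu\in\mathcal P:W_1(\mu,Z)\le\eta\}$. For $\mu\in\mathcal N$ write $\mathsf s_p(\mu)=\frac1p\sum\delta_{y_i}$. Fix a continuous cutoff $\chi:[0,\infty)\to[0,1]$ equal to one on $[0,\delta]$ and zero on $[2\delta,\infty)$. Define
$$m_i=\int\chi(|x-y_i|)\,d\mu,\qquad x_i=\frac1{m_i}\int x\,\chi(|x-y_i|)\,d\mu,\qquad\Pi(\mu)=\frac{\sum m_i\delta_{x_i}}{\sum m_i}.$$
As $\eta\to0$, the masses $\mu(B(y_i,\delta/2))$ tend to $1/p$, uniformly on $\mathcal N$. So for small $\eta$ the map $\Pi:\mathcal N\to\Omega_p$ is continuous, and it is the identity on $\mathcal N\cap\mathcal B_p$. Put
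$$\Sigma=\Pi^{-1}(Z),\qquad\partial\Sigma=\{\mu\in\Sigma:W_1(\mu,Z)=\eta\}.$$
Both sets are compact, and $\Sigma\cap\mathcal B_p=Z$.

**Lemma 10.** *For small $\eta$, we have $\mathcal J(f)>p$ whenever $\mu_f\in\Sigma$. Moreover, there is $\delta_1>0$ such that $\mathcal J(f)\ge p+\delta_1$ whenever $\mu_f\in\partial\Sigma$.*

*Proof.* Let $\|f\|=1$ and $\mu_f\in\Sigma$. For $t\in[\delta/2,\delta]$, put $f_i=f1_{B(y_i,t)}$ and $f_0=f-\sum_{i=1}^pf_i$. Define
$$m(t)=\|f_0\|^q,\qquad A(t)=\sum_{i=1}^p\|f_i\|_1.$$
The numbers $m_i$ are all equal, so $\|f_i\|^q\le m_i\le1/p$ for $i\ge1$. Since $2/q=1+1/\beta$, this gives
$$\sum_{i=1}^p\|f_i\|^2\le p^{-1/\beta}(1-m(t)).$$
The interactions between distinct $f_i$ with $i\ge1$ total at most $\Lambda_0A(t)^2$. So (3.10) yields
$$\langle Kf,f\rangle\le p^{-1/\beta}(1-m(t))-2A(t)^2+2\langle Kf_0,f\rangle.$$
For $\delta/2\le s<t$, split $f$ into its parts outside and inside $\bigcup B(y_i,s)$. This gives
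$$\langle Kf_0,f\rangle\le Cm(s)^{2/q}+C(t-s)^{-\lambda}m(s)^{1/q}A(t).$$
Since $\langle Kf,f\rangle=\mathcal J(f)^{-1/\beta}$, we obtain
$$p^{-1/\beta}m(t)+A(t)^2\le\frac{C\,m(s)^{2/q}}{(t-s)^{2\lambda}}+p^{-1/\beta}-\mathcal J(f)^{-1/\beta},\tag{6.1}$$
with $C$ independent of $\eta$.

Now take a sequence $f^{(k)}$ of such functions with $\limsup\mathcal J(f^{(k)})\le p$. Let $\bar m(t)$ be the upper limit of the corresponding quantities $m(t)$. With $t_j=\frac34\delta-2^{-j-2}\delta$, inequality (6.1) gives
$$\bar m(t_{j+1})\le C\,4^{\lambda j}\,\bar m(t_j)^{2/q}.$$
Here $2/q>1$, and $\bar m(t_0)$ is as small as we wish when $\eta$ is small. De Giorgi's iteration gives $\bar m(3\delta/4)=0$. Applying (6.1) once more, with $s=3\delta/4$ and $t=\delta$, we get $\|f^{(k)}\|_1\to0$. A constant sequence cannot do this, which proves the first assertion.

For the second assertion, pass to a limit $\mu_{f^{(k)}}\to\mu\in\Sigma$. This measure is carried by $p$ disjoint balls, each of mass $1/p$. In particular, all its atoms have mass at most $1/p$.

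Partition $M$ into finitely many small cells $Q$ with $\mu$-null boundaries. Since $\|f^{(k)}\|_1\to0$, the interactions between distinct cells tend to zero. On each cell, the sharp HLS inequality holds up to a factor that tends to one with the mesh. Summing the resulting bounds $\mu(Q)^{2/q}$ and letting the mesh tend to zero gives
$$p^{-1/\beta}\le\limsup_k\langle Kf^{(k)},f^{(k)}\rangle\le\int\mu(\{x\})^{1/\beta}\,d\mu(x).$$
So $\mu$ consists of $p$ atoms of mass $1/p$. Hence $\mu\in\Sigma\cap\mathcal B_p=Z$. The measures $\mu_{f^{(k)}}$ therefore cannot all lie in $\partial\Sigma$, which proves the second assertion. ∎

### Proof of Theorem B

Let $p=2^k$ be large, and put $\varepsilon_p=p^{-1-1/(2\lambda)}$. By (3.9),
$$pE(\varepsilon)\le p+\kappa_p\quad(0<\varepsilon\le\varepsilon_p),\qquad\kappa_p:=Cp\,\varepsilon_p\log(1/\varepsilon_p)\longrightarrow0.$$
For $\sigma\in Y$ and $\varepsilon=\varepsilon_p$, Lemma 9 gives $\sum_{i\ne j}\varepsilon_{ij}\ge cp(p\varepsilon_p)^\lambda=cp^{1/2}\ge1$. By Lemma 6,
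$$\mathcal J(F_{\varepsilon_p}\sigma)\le p+\kappa_p-c_1<p\qquad(\sigma\in Y).\tag{6.2}$$

**Claim.** *There is a PS level in $(p,p+\kappa_p]$.*

Suppose not. Take $\delta_1\le\kappa_p$ as in Lemma 10. The flow carries $\{\mathcal J\le p+\kappa_p\}$ into $\{\mathcal J<p+\delta_1\}$ in some time $t_*$. Choose $\varepsilon_0<\varepsilon_p/2$ so that $pE(\varepsilon)<p+\delta_1$ for $\varepsilon\le2\varepsilon_0$. Let $t(\varepsilon)\ge0$ be continuous, equal to zero for $\varepsilon\le\varepsilon_0$ and to $t_*$ for $\varepsilon\ge2\varepsilon_0$.

Define a continuous map $G:Y\times[0,\varepsilon_p]\to\mathcal P$ by
$$G(\sigma,\varepsilon)=\mu_{\varphi_{t(\varepsilon)}F_\varepsilon\sigma}\quad(\varepsilon>0),\qquad G\Big(\sum t_i\delta_{a_i},0\Big)=\frac{\sum t_i^q\delta_{a_i}}{\sum t_i^q}.$$
The last formula defines a diffeomorphism of $\Omega_p$ that preserves $Y$ and $Z$. By Lemma 10, $G$ avoids $\partial\Sigma$. By (6.2), $G(\cdot,\varepsilon_p)$ avoids $\Sigma$.

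We check that the closed set $G^{-1}(\Sigma)$ is compact. Its slice at $\varepsilon=0$ is the finite set $Y\cap Z$. Its other points satisfy $\mathcal J(F_\varepsilon\sigma)>p$. Consider a sequence of such points converging to $(\sigma,\varepsilon)\in\mathcal B_p\times[0,\varepsilon_p]$.

* If $\varepsilon>0$, then $\mathcal J(F_\varepsilon\sigma)\ge p>(p-1)E(\varepsilon)$, so $\sigma\in\Omega_p$.
* If $\varepsilon=0$, then Lemma 7 gives $\sigma\in\Sigma\cap\mathcal B_p=Z\subset\Omega_p$.

In both cases $\sigma\in Y$, because $Y$ is closed in $\Omega_p$. This proves compactness.

On the open set $\{W_1(G,Z)<\eta\}$, the map $\Pi\circ G$ is continuous with values in $\Omega_p$, and the preimage of $Z$ is the compact set $G^{-1}(\Sigma)$. So the mod 2 intersection number of $\Pi\circ G(\cdot,\varepsilon)$ with $Z$ is independent of $\varepsilon$. It is odd at $\varepsilon=0$ by Lemma 9, and it is zero at $\varepsilon=\varepsilon_p$. This contradiction proves the claim.

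By (2.4), for every large $p=2^k$ there is a solution $f$ for which the fractional part of $\|f\|^q$ lies in $(0,\kappa_p]$. Since $\kappa_p\to0$, the quantity $\|f\|^q=\int(Kf)^{r+1}$ takes infinitely many values on solutions.

Finally, suppose the solutions were uniformly bounded. The operator $K:L^\infty\to C(M)$ is compact, and solutions satisfy $\|f\|^q\ge\inf\mathcal J>0$. So they would form a compact set of positive functions in $C(M)$.

Near each of them, $f\mapsto f^{1/r}-Kf$ is a real-analytic Fredholm map, and it is the gradient of $\mathcal I/2\beta$. Lyapunov–Schmidt reduction identifies the nearby solutions with the critical points of a real-analytic function of finitely many variables, with critical values $\mathcal I(f)=\|f\|^q$. Such a function is locally constant on its critical set. By compactness, $\|f\|^q$ would take only finitely many values, a contradiction. ∎

### Proof of Theorem A

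If all $e_j$ vanish identically, apply Proposition 8. Otherwise consider the first $e_j$ that does not. If it is positive somewhere, apply Theorem B. If it is negative somewhere, then (3.4) gives $0<\inf\mathcal J<1$, and (2.4) gives a solution. Lemma 1 completes the proof. ∎

## 7. Proofs of the corollaries

**Corollary 1(a)** is Theorem A for $P=P_\gamma$.

**Corollary 1(b).** We first show that $P=P_\gamma$ satisfies
$$\phi\in C^\infty(M),\ \phi\ge0\quad\Longrightarrow\quad P\phi\le0\ \text{ outside }\operatorname{supp}\phi.\tag{7.1}$$
By continuity in $\gamma$ we may assume $\gamma\ne\frac12$. Put $s=\frac n2+\gamma$. By [GZ] there is a solution of $-\Delta_{g_+}u=s(n-s)u$ of the form
$$u=\rho^{n-s}u_0+\rho^su_1,\qquad u_0|_M=\phi,\quad u_1|_M=S(s)\phi,$$
with $u_0,u_1$ smooth up to $M$.

Since $\gamma<1$, the negative part $u_-$ is $O(\rho^{n/2+\theta})$ for some $\theta>0$, so it belongs to $L^2(X)$. Testing the equation with cutoffs of $u_-$ and using $\lambda_1(-\Delta_{g_+})>s(n-s)$ gives $u_-=0$.

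The Taylor series of $u_0$ at $M$ is determined locally by $\phi$, so it vanishes outside $\operatorname{supp}\phi$. There $S(s)\phi\ge0$. Since $\Gamma(-\gamma)<0$, this proves (7.1).

For smooth $\phi$, approximate $\phi_+$ and $\phi_-$ in $H^1$ by smooth nonnegative functions with disjoint supports. Then (7.1) gives $\langle P\phi_+,\phi_-\rangle\le0$. Let $\mu_1$ be the lowest eigenvalue of $P$. Testing with $\phi_-$ shows that $P+c$ satisfies (MP) for every $c>-\mu_1$.

The same inequality shows that there is a first eigenfunction $\phi_1\ge0$. It is positive, as in Lemma 1, because the kernel of $(P+c)^{-1}$ is nonnegative everywhere and positive near the diagonal. There are three cases.

* If $\mu_1>0$, then $P$ is admissible and Theorem A applies.
* If $\mu_1=0$, then $\phi_1$ gives a metric with $Q_\gamma=0$.
* If $\mu_1<0$, then small and large multiples of $\phi_1$ are a subsolution and a supersolution of $Pu=-u^r$. For large $c$, the monotone iteration $u\mapsto(P+c)^{-1}(cu-u^r)$ converges to a positive solution, which is smooth by bootstrapping. ∎

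**Corollary 1(c).** By the preceding proof, $P_\gamma$ is admissible. We show that $e_1$ is a positive multiple of $H$, so that Theorem B applies. Note that $\lambda>1$.

Let $p_1(\xi)$ be the part of order $2\gamma-1$ of the symbol of $P_\gamma$ at the center $a$ of normal coordinates. Then $K_1$ is the Fourier multiplier with symbol $-c|\xi|^{-4\gamma}p_1(\xi)$, where $c>0$. By (3.8), $e_1(a)$ is a positive multiple of the spherical mean of $p_1$.

For the model metric $\rho^{-2}(d\rho^2+g)$, the operator $P_\gamma$ equals $(-\Delta_g)^\gamma$ modulo smoothing operators, so $p_1=0$. The formula of [JS] for the principal symbol of a difference of scattering operators then shows that, in general, $p_1$ is a universal linear function of $g_1(a)$. Its spherical mean is therefore a universal multiple of $\operatorname{tr}g_1(a)$.

To find the sign, take $g_+=\rho^{-2}(d\rho^2+e^{2\rho/n}|dx|^2)$ near a flat torus. Here $H=-1/n$. Separate variables by $u=\rho^{\lambda/2}v(\rho)e^{ix\cdot\xi}$ with $v(0)=1$. Up to a positive factor and a rapidly decreasing error, the symbol of $P_\gamma$ is the critical value of
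$$\int e^\rho\rho^{1-2\gamma}\Big(v'^2+e^{-2\rho/n}|\xi|^2v^2-\frac\lambda{2\rho}v^2\Big)d\rho.$$
Rescale by $t=|\xi|\rho$. Let $\phi$ be the decaying solution of $(t^{1-2\gamma}\phi')'=t^{1-2\gamma}\phi$ with $\phi(0)=1$. The coefficient of $|\xi|^{2\gamma-1}$ is
$$\begin{aligned}&\int_0^\infty\Big[t^{2-2\gamma}\Big(\phi'^2+\big(1-\tfrac2n\big)\phi^2\Big)-\tfrac\lambda2t^{-2\gamma}\phi^2\Big]dt\\&\qquad=-\int_0^\infty\Big(\tfrac{n-1}2+\tfrac2nt^2\Big)t^{-2\gamma}\phi^2\,dt<0.\end{aligned}$$
The equality follows by testing the equation for $\phi$ with $t\phi$. So $e_1$ has the sign of $H$. ∎

**Corollary 2.** The coercive operator $-\Delta+h$ is admissible, with $\gamma=1$ and $\lambda=n-2$. Hadamard's parametrix gives $K_1=0$, hence $e_1=0$. By Theorem B, it suffices to show that $e_2$ is a positive multiple of $h-\frac{n-2}{4(n-1)}\mathrm{Scal}$.

For $n=4$, the logarithmic coefficient in the parametrix is $\ell=\frac{c_*}2\big(\frac16\mathrm{Scal}-h\big)$. Since $e_2=-\beta m_0^2\ell$, the assertion follows.

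For $n\ge5$, the kernel $K_2$ is a universal linear expression in $h(a)$ and the curvature tensor at $a$. Its $h$-term is $-\frac{h(a)}{2(n-4)}|x-y|^2K_0$. By (3.8) and rotational invariance,
$$e_2=\alpha_n\,(h-\alpha_n'\,\mathrm{Scal})$$
for dimensional constants $\alpha_n>0$ and $\alpha_n'$.

To determine $\alpha_n'$, take the conformal Laplacian of the round sphere. There $\mathcal J\ge1$ by the sharp HLS inequality, so $e_2\ge0$. By (E3) all solutions have the same energy, so Theorem B excludes $e_2>0$. Hence $e_2=0$ for this operator, and $\alpha_n'=\frac{n-2}{4(n-1)}$. ∎
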